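\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\E{{\mathbb E}}
\def\bx{{\mathbf x}}\def\eps{\varepsilon}\def\d{\,{\rm d}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Almost all diagonal ellipsoids]{Lattice points in almost all diagonal ellipsoids of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the number of integer solutions of
$$\alpha_1n_1^2+\dots+\alpha_dn_d^2\le R^2.$$
Jarn\'ik showed in 1928 that the remainder in this problem is $O(R^{d/2+\eps})$ for almost all $\alpha$, while by a theorem of Landau it is never $o(R^{(d-1)/2})$. We prove that the exponent for almost all $\alpha$ is $(d-1)/2+o(1)$ as $d\to\infty$.
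\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the lattice point problem for a typical ellipsoid whose axes are the coordinate axes. For $\alpha\in\R_{>0}^d$ put
$$E_\alpha(R):=\#\{\mathbf n\in\Z^d:\alpha_1n_1^2+\dots+\alpha_dn_d^2\le R^2\}-\frac{V_dR^d}{\sqrt{\alpha_1\cdots\alpha_d}},$$
where $V_d$ is the volume of the unit ball. The problem is to find the order of growth of $E_\alpha(R)$ for almost all $\alpha$.

Landau \cite{La} proved that $E_\alpha(R)=\Omega(R^{(d-1)/2})$ for every $\alpha$. For $d\ge4$ and almost all $\alpha$, Jarn\'ik \cite{Ja} obtained
\begin{equation}\label{jarnik}
E_\alpha(R)\ll R^{d/2+\eps}.
\end{equation}
The exponent $d/2$ also appears in Schmidt's theorem \cite{Sc} on almost all lattices. G\"otze \cite{Go98} conjectured that Landau's exponent is the true one for generic ellipsoids. We show that in large dimension it is asymptotically the true one already in Jarn\'ik's diagonal family.

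\begin{theorem}\label{thm1}
There are absolute constants $c>0$ and $d_0$ with the following property. Let $d\ge d_0$ and $\eps_d=\exp(-c\sqrt{\log d})$. Then for Lebesgue almost all $\alpha\in\R_{>0}^d$ one has
$$E_\alpha(R)\ll_\alpha R^{(d-1)/2+\eps_d}\qquad(R\ge1).$$
\end{theorem}

By Landau's theorem the exponent is optimal up to $\eps_d$, so the gap of $1/2$ between the classical bounds is replaced by one that tends to zero. We do not obtain the exact exponent $(d-1)/2$ in any fixed dimension, and the theorem says nothing for small $d$.

For $d\ge5$ the best bound valid for all ellipsoids is $O(R^{d-2})$; see \cite{BG,Go04}. Mean square bounds of the conjectured size were given by Hofmann, Iosevich and Weidinger \cite{HIW} for diagonal ellipsoids with $d=2,3$, and by Kelmer \cite{Ke} for compact sets of lattices in any dimension. Such bounds control $E_\alpha(R)$ only along sparse sequences of radii. Note also that the diagonal forms are a null set among all forms, so results on almost all lattices do not apply to them.

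Like Jarn\'ik, we write the remainder as an integral of a product of $d$ theta functions. Estimating the integrand in absolute value gives \eqref{jarnik}, and we need a further saving of almost $R^{1/2}$, uniformly in the radius. At low frequencies we introduce the variables in blocks and show that each block is very unlikely to increase the supremum much. At high frequencies we take a large moment over a few of the coefficients. This leads to multiple correlations of theta functions, which we interpret on the metaplectic group, as in Marklof \cite{Ma}.

The correlations are bounded by counting the horocycle orbits that correlate with a given function (Lemma \ref{count}). The mechanism is the shearing of nearby orbits that underlies Ratner's classification of joinings \cite{Ra}. Polynomial rates for two factors of $\SL_2$ are due to Lindenstrauss, Mohammadi and Wang \cite{LMW}, and Lindenstrauss, Mohammadi and Yang \cite{LMY} have outlined a proof for any number of factors. Our Proposition \ref{joint} is of the same kind, but we derive it directly from mixing and do not use these results. The last section contains an application to Weyl's law for boxes.

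\medskip
{\bf Notation:} We fix $A\ge2$ and take $\alpha_1,\dots,\alpha_d$ independent and uniform in $[1/A,A]$. Expectations are denoted by $\E$. Inside an expectation, $\alpha$ without an index is one such variable. Implied constants may depend on $A,d,\eps$, and in Section \ref{sec4} on the integers $r,n,p$. The constants $C,C_0,\kappa$ are absolute, and $C$ may change between occurrences.

\section{Reduction to oscillatory integrals}

Fix $0<\eps<1/10$ and put
$$\rho:=\lceil16/\eps\rceil,\qquad\delta:=\eps/(10\rho).$$
For large $R$ we write
$$y:=R^{-2},\qquad z:=t+iy,\qquad\mathcal X:=[R^2/2,4R^2],\qquad T_1:=R^{-1+\delta}.$$
Let $N(x)$ be the number of lattice points in the ellipsoid $\sum\alpha_in_i^2\le x$, and let $V(x)$ be its volume. Let $N^*(x)$ and $V^*(x)$ be their averages over $[x,x+H]$, where $H=R^{-d}$. Since $N^*(x-H)\le N(x)\le N^*(x)$ and $V(x+H)-V(x-H)\ll1$, it suffices to bound $N^*-V^*$ on $\mathcal X$.

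Let $\theta(w)=\sum_{m\in\Z}e^{\pi im^2w}$. Laplace inversion in the variable $s=-\pi iz$ gives
\begin{equation}\label{perron}
N^*(x)-V^*(x)=2\,{\rm Re}\int_0^\infty\Xi(t)e^{-\pi ixz}\omega_0(t)\d t,
\end{equation}
where
$$\Xi(t):=\prod_{i=1}^d\theta(\alpha_iz)-\prod_{i=1}^d(-i\alpha_iz)^{-1/2},\qquad\omega_0(t):=\frac{e^{sH}-1}{2s^2H}.$$
Note that $\omega_0(t)\ll|z|^{-1}\min(1,R^d/|z|)$ and $e^{-\pi ixz}=e^{\pi xy}e^{-\pi ixt}$ with $e^{\pi xy}\asymp1$. We normalize the theta function by setting
$$f(\alpha,t):=(\alpha y)^{1/4}\theta(\alpha z).$$
Let $\hgt(w)$ be the maximum of ${\rm Im}(\gamma w)$ over $\gamma\in\SL_2(\Z)$. The transformation laws of $\theta$ give
\begin{equation}\label{thetabd}
({\rm Im}\,w)^{1/4}|\theta(w)|\ll\hgt(w)^{1/4}.
\end{equation}

\begin{lemma}\label{L2}
For $t\ge1/R$ one has $\E|f(\alpha,t)|^2\ll\E\hgt(\alpha z)^{1/2}\ll\log^2R$.
\end{lemma}

\begin{proof}
The quantity $\hgt(\alpha z)^{1/2}$ is the maximum of $(\alpha y)^{1/2}/|c\alpha z+e|$ over coprime $c,e$. Terms larger than $1$ have $1\le|c|\ll R$. Hence
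$$\hgt(\alpha z)^{1/2}\ll1+\frac1R\sum_{1\le c\ll R}\frac1{cy+\dist(c\alpha t,\Z)}.$$
The $c$-th summand has expectation $\ll(1+1/(ct))\log R$.
\end{proof}

Theorem \ref{thm1} will follow from two estimates.

\begin{proposition}\label{low}
With probability $1-O(R^{-\delta/2})$ one has
$$\sup_{x\in\mathcal X}\Big|\int_0^{T_1}\Xi(t)e^{-\pi ixz}\omega_0(t)\d t\Big|\ll R^{(d-1)/2+\eps}.$$
\end{proposition}

\begin{proposition}\label{high}
Suppose that $d\ge\exp(C\log^2(1/\eps))$. Let $T\ge T_1$, $U=\min(T,1)$ and $J=[T,T+U]$. Then, uniformly in $T$ and in measurable functions $\omega$ with $|\omega|\le1$,
$$\E\sup_{x\in\mathcal X}\Big|\frac1U\int_J\omega(t)\prod_{i=1}^df(\alpha_i,t)\,e^{-\pi ixt}\d t\Big|\ll R^{-1/2+\eps}.$$
\end{proposition}

\section{The low frequencies}

In this section we prove Proposition \ref{low}. Put $\beta_i=1/\alpha_i$. By the inversion formula for $\theta$,
$$\Xi(t)=\prod_{i=1}^d(-i\alpha_iz)^{-1/2}\sum_{\mathbf m\in\Z^d\setminus\{0\}}\exp\Big(-\frac{\pi i}z\sum_i\beta_im_i^2\Big).$$
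For $t\le R^{-3/2}$ we have $y/|z|^2\ge R/2$, and $\Xi(t)$ is exponentially small. We cover the remaining range by $O(\log R)$ intervals $[T,2T]$ with $R^{-3/2}\ll T\le T_1/2$. Fix one of them and put $M=TR$. Up to a bounded factor its contribution is
\begin{equation}\label{dual}
T^{-d/2}\sum_{\mathbf m\ne0}D\Big(x,\sum_i\beta_im_i^2\Big),
\end{equation}
where
$$D(x,q):=\frac1T\int_T^{2T}\omega(t)e^{-\pi i(xt+q/z)}\d t,\qquad\omega(t):=T^{d/2+1}(-iz)^{-d/2}\omega_0(t).$$
Here $\omega\ll1$ and $\omega'\ll1/T$.

For $q\ge0$ the function $|e^{-\pi iq/z}|$ is monotone in $t$ and at most $e^{-q/(2M^2)}$. The phase $xt+qt/|z|^2$ is convex. If $q\le M^2/4$ its derivative is at least $R^2/4$, and otherwise its second derivative is $\gg R^2/T$. The first and second derivative tests give
\begin{equation}\label{D0}
D(x,q)\ll(MR)^{-1/2}e^{-q/(2M^2)}\qquad(x\in\mathcal X,\ q\ge0).
\end{equation}
If $M\le1$, this shows that \eqref{dual} is $O(R^{(d-1)/2})$.

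Now let $1\le M\le R^\delta$. By \eqref{D0} we may restore the term $\mathbf m=0$ at a cost of $O(R^{(d-1)/2})$. For $0\le j\le d$ define
$$D_j(x,q):=M^{-j/2}\sum_{\mathbf m\in\Z^j}D\Big(x,q+\sum_{i\le j}\beta_im_i^2\Big),\qquad S_j:=\sup_{x\in\mathcal X,\,q\ge0}|D_j(x,q)|.$$
Since $T^{-d/2}M^{d/2}=R^{d/2}$, it is enough to show that $S_d\ll R^{-1/2+3\eps/4}$ with probability $1-O(R^{-3\delta/4})$.

Summing under the integral, we obtain $D_j$ from $D$ by multiplying $\omega(t)$ by $\prod_{i\le j}M^{-1/2}\theta(-\beta_i/z)$. This product has size $\asymp\prod_{i\le j}|f(\alpha_i,t)|$. Let $\mathcal A_j$ be the event
$$\frac1T\int_T^{2T}\prod_{i\le j}|f(\alpha_i,t)|^2\d t\le R^\delta.$$
By Lemma \ref{L2} it fails with probability $O(R^{-3\delta/4})$. On $\mathcal A_j$ we have
\begin{equation}\label{crude}
D_j(x,q)\ll R^\delta e^{-q/(2M^2)},\qquad\nabla D_j(x,q)\ll R^{1+\delta}.
\end{equation}
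Moreover, with $z'=t'+iy$,
$$\int_0^\infty e^{-\pi iq/z}\,\overline{e^{-\pi iq/z'}}\d q\ll\frac{T^2}{|t-t'|+y}.$$
So on $\mathcal A_j$ Schur's test gives
\begin{equation}\label{DL2}
\int_0^\infty|D_j(x,q)|^2\d q\ll TR^\delta\log R\ll R^{-1+3\delta}.
\end{equation}

\begin{lemma}\label{block}
Let $b=2\rho$ and $j+b\le d$. With probability $1-O(R^{-3\delta/4})$ one has
$$S_{j+b}\ll(\log R)^b\big(S_j+M^\rho R^{-1/2+\eps/2}\big).$$
\end{lemma}

\begin{proof}
Fix $\alpha_1,\dots,\alpha_j$ such that $\mathcal A_j$ holds, and fix $(x,q)$. We have
\begin{equation}\label{recur}
D_{j+b}(x,q)=M^{-b/2}\sum_{\mathbf m\in\Z^b}D_j(x,q+q_{\mathbf m}),\qquad q_{\mathbf m}:=\sum_{i\le b}\beta_{j+i}m_i^2.
\end{equation}
By \eqref{crude} we may restrict to $|m_i|\le M_1:=M\log R$, with an error $O(1/R)$. Call such an $\mathbf m$ \emph{large} if $|D_j(x,q+q_{\mathbf m})|>R^{-1/2+\eps/2}$. By \eqref{DL2}, this confines $q_{\mathbf m}$ to a fixed set of measure $O(R^{3\delta-\eps})$.

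Suppose that the vectors $(m_1^2,\dots,m_b^2)$ belonging to $\rho$ values of $\mathbf m$ are linearly independent. Their matrix has a $\rho\times\rho$ minor of absolute value at least $1$, and the $\beta_i$ have bounded densities. Hence these $\rho$ values are all large with probability $O(R^{(3\delta-\eps)\rho})$. The probability that some such $\rho$-tuple is large is therefore
$$\ll(M_1^bR^{3\delta-\eps})^\rho\ll R^{-\eps\rho/2}\le R^{-8}.$$

If there is no such tuple, the vectors $(m_i^2)_i$ with $\mathbf m$ large lie in a subspace of dimension less than $\rho$. Such a subspace projects injectively to some $\rho$ coordinates, so there are $O(M_1^\rho)$ large values. Then \eqref{recur} gives
$$D_{j+b}(x,q)\ll M^{-\rho}\big(M_1^\rho S_j+M_1^{2\rho}R^{-1/2+\eps/2}\big).$$
With probability $1-O(1/R)$ this holds at all $O(R^7)$ points of a grid of mesh $R^{-2}$ in $\mathcal X\times[0,R]$. On $\mathcal A_{j+b}$, the bounds \eqref{crude} extend it to all $x\in\mathcal X$ and $q\ge0$.
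\end{proof}

Let $j_0<b$ be the remainder of $d$ modulo $b$. By \eqref{D0} we have $S_{j_0}\ll M^\rho R^{-1/2}$. Since $M^\rho\le R^{\eps/10}$, repeated use of Lemma \ref{block} gives $S_d\ll R^{-1/2+3\eps/5}\log^dR$ with the required probability. This proves Proposition \ref{low}.

\section{A counting problem}\label{sec4}

Let $G$ be the metaplectic double cover of $\SL_2(\R)$. Its elements are pairs $(g,j)$ with $j$ a holomorphic square root of $g_{21}w+g_{22}$ on the upper half plane. We write $u_h,a_Y,v_c$ for the lifts of the one-parameter groups
$$\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad\begin{pmatrix}Y^{1/2}&0\\0&Y^{-1/2}\end{pmatrix},\qquad\begin{pmatrix}1&0\\c&1\end{pmatrix}.$$
Let $\Gamma$ consist of the pairs $(\gamma,j)$ with $\gamma\in\SL_2(\Z)$ and $\theta(\gamma w)=j(w)\theta(w)$. It has finite index in the preimage of $\SL_2(\Z)$, and it contains $u_2$.

Put $X=\Gamma\backslash G$. We give $X$ the invariant probability measure $\mu$ and the metric induced by a left invariant Riemannian metric on $G$. We set $\hgt(\Gamma g)=\hgt(g\cdot i)$. The function $\log\hgt$ is Lipschitz and $\mu(\hgt>Y)\ll1/Y$. For a fixed bounded $B\subset G$, the map $B\to X$, $g\mapsto\bx g$, is $O(\hgt\bx)$-to-one.

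Let $\|\psi\|$ be the sum of the supremum and the Lipschitz constant of $\psi$. Right translation by $u_h$ multiplies this norm by $O((1+|h|)^2)$. We need two standard consequences of the spectral gap of $X$, namely decay of correlations and equidistribution of expanding horocycles; see \cite[Section 2 and Appendix]{KM}. There is $0<\kappa\le1/2$ such that
\begin{align}
\int\psi(\bx u_h)\psi'(\bx)\d\mu(\bx)&=\mu(\psi)\mu(\psi')+O\big(\|\psi\|\|\psi'\|(1+|h|)^{-\kappa}\big),\label{mix}\\
\int_I\psi(\Gamma u_\xi a_Y)\d\xi&=|I|\,\mu(\psi)+O(\|\psi\|Y^\kappa)\label{horo}
\end{align}
for $h\in\R$, for $0<Y\le1$, and for intervals $I$ of length at most $1$. We fix an even integer $C_0\ge100/\kappa$.

For $W/l$ small we define the box
$$B(l,W):=\{u_sa_{e^\tau}v_c:\ |s|\le W,\ |\tau|\le W/l,\ |c|\le W/l^2\}.$$
It is the conjugate of $B(1,W/l)$ by $a_l$. So it has Haar measure $\asymp(W/l)^3$, and any product of two elements of $B(l,W)\cup B(l,W)^{-1}$ lies in $B(l,3W)$. A maximal disjoint family of translates of $B(l,W/3)$ shows that, for $W\le1$,
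\begin{equation}\label{cover}
\{\hgt\le Y\}\text{ is covered by }O\big(Y(l/W)^3\big)\text{ sets }\bx B(l,W).
\end{equation}
For $1+ch>0$ we have the identity
\begin{equation}\label{shear}
u_sa_{e^\tau}v_c\,u_h=u_{s+e^\tau h/(1+ch)}\;a_{e^\tau(1+ch)^{-2}}\;v_{c/(1+ch)}.
\end{equation}

We let $u_h$ act diagonally on $X^r$. A \emph{segment measure of length $\Lambda$} is the law of $\bx u_h$, where $\bx$ is a random point of $X^r$ and $h$ is independent of $\bx$ and uniform in $[0,\Lambda]$. Translation by $u_h$ changes such a measure by $O(|h|/\Lambda)$ in total variation. A probability measure $\nu$ on $X^r$ is \emph{$\Delta$-equidistributed} if
$$\Big|\int\psi_1\otimes\dots\otimes\psi_r\d\nu-\prod_j\mu(\psi_j)\Big|\le\Delta\prod_j\|\psi_j\|$$
for all $\psi_1,\dots,\psi_r$. The following is a form of Pliss's lemma \cite{Pl}.

\begin{lemma}\label{pliss}
Let $\nu$ be a segment measure of length $\Lambda$, and let $\Phi$ be continuous with $|\Phi|\le1$ and $|\int\Phi\d\nu|\ge3\sigma$. Let $0<l_1,\dots,l_n\le\sigma\Lambda/2$. Then the set of $\bx$ with
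$$\Big|\frac1{l_i}\int_0^{l_i}\Phi(\bx u_h)\d h\Big|>2\sigma\qquad(1\le i\le n)$$
has $\nu$-measure at least $\sigma/2$.
\end{lemma}

\begin{proof}
We may assume that $\int\Phi\d\nu>0$. On a given orbit segment, call $h$ bad if ${\rm Re}\,\Phi$ has average at most $2\sigma$ on one of the intervals $[h,h+l_i]$. Working from left to right, we cover the bad points of $[0,\Lambda-\sigma\Lambda/2]$ by such intervals with disjoint interiors. So the average of ${\rm Re}\,\Phi$ on the segment is at most $2\sigma+\sigma/2$ plus the proportion of points that are not bad. Now average over the segments.
\end{proof}

The next lemma is the main step. About $L^{3r}$ boxes are needed to describe the orbits of length $L$ in $X^r$. The lemma shows that very few of these boxes can correlate with any one function.

\begin{lemma}\label{count}
Let $r\ge1$, $K=C_0r$ and $n>K$. Let $k$ be large and put $\sigma=k^{-1/n}$. Let $\Phi=\varphi_1\otimes\dots\otimes\varphi_r$, where $\|\varphi_j\|\le1$ and $\mu(\varphi_j)=0$. Then there is a closed set $\mathcal G\subset X^r$, depending only on the $\varphi_j$, $k$ and $n$, with the following properties.

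(a) If $\nu$ is a $k^{-K^2}$-equidistributed segment measure of length at least $k^{n+2}$, then $\nu(X^r\setminus\mathcal G)\ll1/k$.

(b) Let $w$ be a measurable function with $|w|\le1$. Let $Z(w)$ be the set of $\bx\in\mathcal G$ with
$$\Big|k^{-i}\int_0^{k^i}w(h)\Phi(\bx u_h)\d h\Big|\ge\sigma\qquad(1\le i\le n).$$
Then $Z(w)$ is covered by at most $k^{K^2}$ sets $\bx B(k^n,k)^r$.
\end{lemma}

\begin{proof}
For $\mathbf s\in\R^r$ put
$$\Psi_{\mathbf s}(\bx):=\prod_j\varphi_j(\bx_ju_{s_j})\overline{\varphi_j(\bx_j)},\qquad c(\mathbf s):=\int\Psi_{\mathbf s}\d\mu^r.$$
By \eqref{mix} we have $c(\mathbf s)\ll(1+|\mathbf s|_\infty)^{-\kappa}$. With $\ell=k^{K/2}$, define
$$e_{\mathbf s}(\bx):=\frac1\ell\int_0^\ell\Psi_{\mathbf s}(\bx u_h)\d h-c(\mathbf s),\qquad e(\bx):=\sup_{|\mathbf s|_\infty\le k^4}|e_{\mathbf s}(\bx)|.$$
Let $\mathcal G$ be the set of $\bx$ such that $\hgt\bx_j\le k$ for all $j$ and
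$$k^{-i}\int_0^{k^i}e(\bx u_h)\d h\le1/k\qquad(1\le i\le n).$$

\emph{Proof of (a).} For $|\mathbf s|_\infty\le k^4$, each factor of $\Psi_{\mathbf s}$ is bounded by $1$ and has norm $O(k^8)$. So \eqref{mix} gives $\int|e_{\mathbf s}|^2\d\mu^r\ll k^{16}\ell^{-\kappa}$. Expanding $|e_{\mathbf s}|^2$ gives averages of product functions whose factors have norm $O(k^{16}\ell^4)$. Hence replacing $\mu^r$ by $\nu$ costs $O(k^{(16+2K)r-K^2})=O(k^{-K})$. The function $e_{\mathbf s}(\bx)$ is $O(1)$-Lipschitz in $\mathbf s$, so a grid of mesh $k^{-2}$ yields
$$\int e\d\nu\ll k^{-2}+k^{6r}\big(k^{16-\kappa K/2}+k^{-K}\big)^{1/2}\ll k^{-2}.$$
The same bound holds for $\int e(\bx u_h)\d\nu$ when $0\le h\le k^n$. By Markov's inequality, the conditions on $e$ fail on a set of measure $O(1/k)$. So do the conditions on the heights, since the indicator of $\{\hgt>k\}$ has a majorant of norm $O(1)$ and mean $O(1/k)$.

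\emph{Proof of (b).} Let $l=k^i$ with $K\le i<n$, and let $L=kl$. We claim that
\begin{equation}\label{orth}
\frac1L\int_0^L\Phi(\bx gu_h)\overline{\Phi(\bx u_h)}\d h\ll k^{-\kappa/2}
\end{equation}
for $\bx\in\mathcal G$ and $g\in B(l,3k)^r\setminus B(L,k)^r$.

Let $(s_j,\tau_j,c_j)$ be the coordinates of $g_j$, and put $p_j(h)=s_j+\tau_jh-c_jh^2$. For $0\le h\le2L$ we have $|p_j(h)|\le k^4$ and $p_j'(h)\ll k^2/l$. Also \eqref{shear} gives $\dist(g_ju_h,u_{h+p_j(h)})\ll k^5/l$. Up to $O(1/k)$, the left side of \eqref{orth} is thus the average of $\Psi_{\mathbf p(h)}(\bx u_h)$ over $[0,L]$.

Replace $h$ by $h+h'$, average over $0\le h'\le\ell$, and then replace $\mathbf p(h+h')$ by $\mathbf p(h)$. This costs $O(\ell/L+\ell k^2/l)=O(1/k)$. The average over $h'$ is now $c(\mathbf p(h))+O(e(\bx u_h))$. Since $\bx\in\mathcal G$, the left side of \eqref{orth} equals
$$\frac1L\int_0^Lc(\mathbf p(h))\d h+O(1/k).$$
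As $g\notin B(L,k)^r$, one of the quadratic polynomials $\xi\mapsto p_j(L\xi)$ has a coefficient exceeding $k$ in absolute value. So $|p_j(L\xi)|>k^{1/2}$ outside a subset of $[0,1]$ of measure $O(k^{-1/4})$. The decay of $c$ now gives \eqref{orth}.

Consider the part of $Z(w)$ inside one set $\bx B(l,k)^r$. Choose points $\bx^{(1)},\dots,\bx^{(P)}$ in it successively, each outside the sets $\bx^{(j)}B(L,k)^r$ attached to the earlier ones. The functions $h\mapsto\Phi(\bx^{(j)}u_h)$ lie in the unit ball of $L^2([0,L],\d h/L)$. By \eqref{orth} their mutual inner products have modulus at most $\sigma^2/2$. Each has an inner product with $\overline w$ of modulus at least $\sigma$. Adding them with suitable phases and applying Cauchy's inequality, we get
$$(P\sigma)^2\le P+P^2\sigma^2/2.$$
Hence $P\le2\sigma^{-2}$. So this part of $Z(w)$ is covered by at most $2\sigma^{-2}$ translates of $B(L,k)^r$.

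By \eqref{cover} with $W=1$, the set $\mathcal G$ is covered by $O(k^{(3K+1)r})$ translates of $B(k^K,k)^r$. Applying the last step for $i=K,\dots,n-1$ multiplies this number by at most $(2\sigma^{-2})^n=2^nk^2$. The result is less than $k^{K^2}$.
\end{proof}

\begin{lemma}\label{half}
Let $0\le r'<r$, and let $\nu$ be a segment measure on $X^{r+r'}$ of length at least $1/\Delta$. Suppose that its projections to the first $r$ factors, and to each single factor, are $\Delta$-equidistributed. If $\|\varphi_j\|\le1$ for all $j$ and $\mu(\varphi_j)=0$ for $j\le r$, then
$$\int\varphi_1\otimes\dots\otimes\varphi_{r+r'}\d\nu\ll\Delta^{(C_0r)^{-5}}.$$
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is small. Apply Lemma \ref{count} to $\varphi_1,\dots,\varphi_r$ with $n=K^2$ and $k=\Delta^{-1/K^3}$. Put $L=k^n$ and note that $\sigma=\Delta^{1/K^5}$.

Suppose that the integral has modulus at least $3\sigma$. Apply Lemma \ref{pliss} with $l_i=k^i$ to obtain a set of measure at least $\sigma/2$. Remove the points $(\bx,\bx')\in X^r\times X^{r'}$ with $\bx\notin\mathcal G$ or with some $\hgt\bx_j'>k$. This leaves a set $\mathcal Y$ with $\nu(\mathcal Y)\ge\sigma/4$.

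By \eqref{cover}, the remaining $\bx'$ lie in $O((k^4L^3)^{r'})$ translates of $B(L,1/k)^{r'}$. By \eqref{shear}, on each translate the function $h\mapsto\prod_j\varphi_{r+j}(\bx_j'u_h)$ is within $O(1/k)$ of a single function $w$ on $[0,L]$, with $|w|\le1$. The corresponding $\bx$ lie in $Z(w)$, and hence in $k^{K^2}$ translates of $B(L,k)^r$.

The indicator of $\bx_jB(L,k)$ has a majorant of norm $O(L^2)$ supported in $\bx_jB(L,3k)$ and bounded by $1$. Each translate of $B(L,k)^r$ therefore has measure $\ll(k/L)^{3r}+\Delta L^{2r}\ll(k/L)^{3r}$ under the projection of $\nu$. Since $r'\le r-1$, we find that
$$\nu(\mathcal Y)\ll(k^4L^3)^{r'}k^{K^2}(k/L)^{3r}\le k^{7r-2K^2}\le1/k.$$
This is a contradiction.
\end{proof}

\begin{proposition}\label{joint}
Let $p\ge2$, and let $\nu$ be a segment measure on $X^p$ of length at least $1/\Delta$. Let $I\subset\{1,\dots,p\}$ have more than $p/2$ elements. Suppose that the projections of $\nu$ to each single factor, and to each pair of factors in $I$, are $\Delta$-equidistributed. If $\mu(\varphi_j)=0$ for $j\in I$, then
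$$\int\varphi_1\otimes\dots\otimes\varphi_p\d\nu\ll\Delta^{\exp(-C\log^2p)}\prod_j\|\varphi_j\|.$$
\end{proposition}

\begin{proof}
Suppose that all projections to at most $r$ factors in $I$ are $\Delta'$-equidistributed, where $\Delta'\ge\Delta$. Take test functions on at most $2r-1$ factors in $I$. Write each as a constant plus a function of mean zero, and expand the product. Terms with between $1$ and $r$ factors of mean zero are $O(\Delta')$. Terms with more such factors are bounded by Lemma \ref{half}. So these projections are $O(\Delta'^{(C_0r)^{-5}})$-equidistributed.

Starting from $r=2$, we reach all of $I$ in $O(\log p)$ steps. A last application of Lemma \ref{half}, with $r=|I|$, completes the proof.
\end{proof}

\section{The high frequencies}

We now prove Proposition \ref{high}. All estimates are uniform in $T$. For $t\in J$ we have $1\le t/T\le2$, and we put
$$\bx(\alpha,t):=\Gamma u_{\alpha t}a_{\alpha ty/T},\qquad\Lambda:=R^{1+\delta/2}.$$
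For $\mathbf t\in J^p$, let $\nu_{\mathbf t}$ be the law of $(\bx(\alpha,t_j)u_h)_{j\le p}$, where $h$ is uniform in $[0,\Lambda]$ and independent of $\alpha$. We have
$$\bx(\alpha(1+hy/T),t)=\bx(\alpha,t)u_ha_{1+hy/T},\qquad hy/T\le R^{-\delta/2}.$$
The laws of $\alpha$ and $\alpha(1+hy/T)$ differ by $O(R^{-\delta/2})$ in total variation. Therefore
\begin{equation}\label{transfer}
\E\prod_j\psi_j(\bx(\alpha,t_j))=\int\psi_1\otimes\dots\otimes\psi_p\d\nu_{\mathbf t}+O\Big(R^{-\delta/2}\prod_j\|\psi_j\|\Big).
\end{equation}

\begin{lemma}\label{single}
For $t\in J$ the measure $\nu_t$ is $O(R^{-\kappa\delta})$-equidistributed.
\end{lemma}

\begin{proof}
By \eqref{transfer} it suffices to treat the law of $\bx(\alpha,t)$. Put $\xi=\alpha t$ and $Y=\xi y/T$. If $T\ge1$, cut the range of $\xi$ into intervals of length $\asymp R^{-\kappa\delta}$. On each of them $Y\asymp R^{-2}$ is constant up to a factor $1+O(R^{-\kappa\delta})$, and the claim follows from \eqref{horo}.

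Now let $T<1$. A suitable lift $S$ of the inversion $w\mapsto-1/w$ satisfies
$$Su_\xi a_Y=u_{-1/\xi}\,a_{Y/\xi^2}\,v_{y/T}.$$
The element $S$ multiplies $\theta$ by a constant in its weight $1/2$ action, so it normalizes $\Gamma$. It thus acts on $X$ by an isometry preserving $\mu$. We have $y/T\le1/R$ and $Y/\xi^2\asymp(TR)^{-2}\le R^{-2\delta}$. The variable $-1/\xi$ has size $\asymp1/T$ and runs over an interval of length $\asymp1/T$. On subintervals of length $\asymp R^{-\kappa\delta}$, both its density and $Y/\xi^2$ are constant up to factors $1+O(R^{-\kappa\delta})$. We conclude by \eqref{horo} as before.
\end{proof}

Put $n=\lceil8C_0^2/(\kappa\delta)\rceil$ and $\eta_1=1/(20n^2)$. We call $t,t'\in J$ \emph{linked} if $\nu_{(t,t')}$ is not $R^{-\eta_1}$-equidistributed. This relation is symmetric.

\begin{lemma}\label{pairs}
For each $t\in J$, the set of $t'\in J$ linked to $t$ has measure $O(R^\delta y)$.
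\end{lemma}

\begin{proof}
We use Lemma \ref{count} with $r=1$, $K=C_0$ and $k^n=L:=R^{1+\delta/4}$. Then $k^{K^2}\le R^{\kappa\delta/4}$ and $k^{n+2}\le\Lambda$. So part (a) applies to every $\nu_{t'}$, by Lemma \ref{single}.

Fix $\psi,\varphi$ of norm at most $1$ with $\mu(\varphi)=0$. Let $\mathcal E$ be the set of $t'\in J$ with $|\int\psi\otimes\varphi\d\nu_{(t,t')}|\ge3\sigma$. Put $w_{\alpha,h}(h')=\psi(\bx(\alpha,t)u_{h+h'})$. If $t'\in\mathcal E$, Lemmas \ref{pliss} and \ref{count}(a) show that
\begin{equation}\label{inZ}
\bx(\alpha,t')u_h\in Z(w_{\alpha,h})
\end{equation}
with probability at least $\sigma/4$ over $(\alpha,h)$.

Now fix $(\alpha,h)$. We have $\bx(\alpha,t')u_h=\Gamma u_{\xi'}a_{Y'}$ with $\xi'=\alpha(1+hy/T)t'$ and $Y'\asymp y$. Suppose that the points belonging to $t'$ and $t''$ lie in the same translate of $B(L,k)$. Then
$$u_{\xi'}a_{Y'}\,g\,a_{Y''}^{-1}u_{-\xi''}\in\Gamma$$
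for some $g=u_sa_{e^\tau}v_c\in B(L,3k)$. The lower left entry of this element is an integer of size $\asymp|c|/y\ll kR^{-\delta/2}$. Hence $c=0$. The diagonal entries are then positive integers, so they equal $1$, and $\xi'-\xi''+Y's\in\Z$.

As $|J|\le1$, each translate accounts for a set of $t'$ of measure $O(ky)$. By Lemma \ref{count}(b), the set of $t'$ satisfying \eqref{inZ} has measure $O(k^{K^2+1}y)$. Fubini's theorem gives
\begin{equation}\label{Ebound}
|\mathcal E|\ll\sigma^{-1}k^{K^2+1}y\le k^{K^2+2}y.
\end{equation}

It remains to make this uniform in the test functions. Let $\Delta=\sigma^{1/19}$. Choose a maximal $\Delta$-separated set $\bx_1,\dots,\bx_P$ in $\{\hgt\le1/\Delta\}$, so that $P\ll\Delta^{-4}$. Put
$$b_i(\bx)=\max\big(0,2-\dist(\bx,\bx_i)/\Delta\big),\qquad\chi_i=b_i\Big/\max\Big(1,\sum_jb_j\Big).$$
Then $\|\chi_i\|\ll\Delta^{-5}$. Apply \eqref{Ebound} to the $P^2\le k$ pairs $(\chi_i,\chi_j-\mu(\chi_j))$, after normalizing them, and use Lemma \ref{single}. Outside a set of $t'$ of measure $\ll k^{K^2+3}y\le R^\delta y$ we obtain
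$$\int\chi_i\otimes\chi_j\d\nu_{(t,t')}=\mu(\chi_i)\mu(\chi_j)+O(\Delta^{-10}\sigma)\qquad\text{for all }i,j.$$

If $\|\psi\|\le1$, then $\psi-\sum_i\psi(\bx_i)\chi_i$ is $O(\Delta)$ on $\{\hgt\le1/\Delta\}$ and $O(1)$ elsewhere. The complement of this set has measure $O(\Delta)$ under $\mu$, $\nu_t$ and $\nu_{t'}$. So $\nu_{(t,t')}$ is equidistributed with error $\ll\Delta+\Delta^{-18}\sigma\ll\Delta$. Finally $\Delta\le R^{-1/(19n^2)}=o(R^{-\eta_1})$.
\end{proof}

We now fix the remaining parameters. With $C$ as in Proposition \ref{joint}, let
$$p:=2\lceil6/\eps\rceil,\qquad\eta:=\eta_1\exp(-C\log^2p),\qquad b:=\lceil p/\eta\rceil,\qquad\zeta:=\delta/b.$$
Since $\delta\asymp\eps^2$, the hypothesis on $d$ in Proposition \ref{high} allows us to assume that
\begin{equation}\label{dlarge}
d\ge b\lceil1/\zeta\rceil.
\end{equation}

The function $\Theta(g,j)=\theta(g\cdot i)/j(i)$ is defined on $X$, and $f(\alpha,t)=\Theta(\Gamma u_{\alpha t}a_{\alpha y})$. By \eqref{thetabd} and Cauchy's estimate applied to $w\mapsto\theta(gw)/j(w)$ near $i$, both $\Theta$ and its gradient are $O(\hgt^{1/4})$. Fix a smooth function $0\le\chi\le1$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Put
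$$F:=\Theta\cdot\chi(R^{-4\zeta}\hgt),\qquad f^\flat(\alpha,t):=F(\Gamma u_{\alpha t}a_{\alpha y})=F(\bx(\alpha,t)a_{T/t}).$$
Then $\|F\|\ll R^\zeta$. The central element $(1,-1)$ of $G$ changes the sign of $F$, so $\mu(F)=0$.

\begin{lemma}\label{moment}
Let $w$ be a function on $J$ with $U^{-1}\int_J|w|^2\d t\le1$, and put
$$S(x):=\frac1U\int_Jw(t)\prod_{i=1}^bf^\flat(\alpha_i,t)\,e^{-\pi ixt}\d t.$$
Then $\E\sup_{x\in\mathcal X}|S(x)|\ll R^{-1/2+\eps/2}\log R$.
\end{lemma}

\begin{proof}
The product is $O(R^\delta)$. So the values of $t$ with $|w|\le R^{-1/2}$ or $|w|>R^{1/2}$ contribute $O(R^{\delta-1/2})$. At the cost of a factor $\log R$, we may therefore assume that $\lambda/2<|w|\le\lambda$ wherever $w\ne0$, for some $\lambda\ll R^{1/2}$. Then $U^{-1}\int_J|w|\ll\min(1,1/\lambda)$. By independence,
$$\E|S(x)|^p\le U^{-p}\int_{J^p}|\mathcal K(\mathbf t)|^b\prod_j|w(t_j)|\d\mathbf t,$$
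where
$$\mathcal K(\mathbf t):=\E\prod_{j\le p/2}f^\flat(\alpha,t_j)\overline{f^\flat(\alpha,t_{j+p/2})}.$$

Form a graph on $\{1,\dots,p\}$ by joining $i$ and $j$ when $t_i$ and $t_j$ are linked. Let $c$ be its number of components. If $c>p/2$, let $I$ contain one vertex from each component. By \eqref{transfer}, Lemma \ref{single} and Proposition \ref{joint} we have $\mathcal K(\mathbf t)\ll R^{p\zeta-\eta}$. These $\mathbf t$ therefore contribute $O(R^{p\delta-p})$.

If $c\le p/2$, we use the trivial bound $|\mathcal K|^b\ll R^{p\delta}$. There are $O(1)$ choices of a rooted spanning forest, and we integrate from the leaves to the roots. By Lemma \ref{pairs}, each vertex other than a root gives a factor $\ll\lambda R^\delta y/U\le\lambda/R$. Each root gives a factor $\ll1/\lambda$. The product of these factors is
$$\ll\lambda^{p-2c}R^{-(p-c)}\ll R^{-p/2}.$$
Altogether $\E|S(x)|^p\ll R^{p\delta-p/2}$.

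The derivative of $e^{\pi ixT}S(x)$ is $O(R^\delta)$. Using a grid of $O(R^3)$ points in $\mathcal X$ with mesh $1/R$, we conclude that $\E\sup|S|\ll R^{3/p+\delta-1/2}\le R^{-1/2+\eps/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
By \eqref{dlarge} we can choose $m=\lceil1/\zeta\rceil$ disjoint blocks of $b$ indices. Let $P_j(t)$ and $P_j^\flat(t)$ be the products of $f(\alpha_i,t)$ and of $f^\flat(\alpha_i,t)$ over the $j$-th block. Then
\begin{equation}\label{tele}
\prod_{j\le m}P_j=\sum_{j\le m}P_j^\flat\prod_{l<j}(P_l-P_l^\flat)\prod_{l>j}P_l+\prod_{j\le m}(P_j-P_j^\flat).
\end{equation}
We multiply this by $\omega(t)$ and by the factors $f(\alpha_i,t)$ outside the blocks.

The $j$-th term of the sum becomes $P_j^\flat(t)w(t)$, where $w$ is independent of the $j$-th block. Since $|P_l-P_l^\flat|\le|P_l|$, Lemma \ref{L2} gives $\E\,U^{-1}\int_J|w|^2\ll\log^{2d}R$. Conditioning on $w$ and applying Lemma \ref{moment}, we see that this term contributes $O(R^{-1/2+\eps})$.

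For the last term of \eqref{tele}, note that $|f-f^\flat|\ll R^{-\zeta}\hgt(\alpha z)^{1/2}$. By Lemma \ref{L2} and independence we have $\E|P_j-P_j^\flat|\ll R^{-\zeta}\log^{2b}R$. Estimated in absolute value, the last term contributes $\ll R^{-m\zeta}\log^{2d}R\le R^{-1}\log^{2d}R$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $d\ge\exp(C\log^2(1/\eps))$, so that in particular $\delta d\ge1$. We split the integral \eqref{perron} at $T_1$. The range $t\le T_1$ is covered by Proposition \ref{low}. In the range $t\ge T_1$, the second product in $\Xi$ contributes $\ll T_1^{-d/2}\le R^{(d-1)/2}$.

The first product has the form $R^{d/2}\prod_i\alpha_i^{-1/4}f(\alpha_i,t)$. We divide $[T_1,\infty)$ into consecutive intervals $J=[T,T+\min(T,1)]$. They satisfy $\sum_J|J|\sup_J|\omega_0|\ll\log R$. By Proposition \ref{high}, the supremum over $x\in\mathcal X$ of their total contribution has expectation $O(R^{(d-1)/2+\eps}\log R)$.

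By Markov's inequality we deduce that
$$\sup_{x\in\mathcal X}|N^*(x)-V^*(x)|\ll R^{(d-1)/2+2\eps}$$
with probability $1-O(R^{-\delta/2})$. Let $R$ run through the powers of $2$ and apply the Borel--Cantelli lemma. This gives $E_\alpha(R)\ll_\alpha R^{(d-1)/2+2\eps}$ for all $R\ge1$ and almost all $\alpha\in[1/A,A]^d$.

The condition on $d$ does not involve $A$, so we may let $A\to\infty$. The theorem follows on taking $\eps=\exp(-\sqrt{(\log d)/C})$ with $d$ large. \qed

\section{Weyl's law for almost all boxes}

Theorem \ref{thm1} is also a bound for the Weyl remainder of almost every rectangular flat torus. It has the following counterpart for domains with boundary.

\begin{corollary}
Let $d\ge\max(d_0,5)$. For almost all $(\ell_1,\dots,\ell_d)\in\R_{>0}^d$, the number of Dirichlet eigenvalues of $\prod_i[0,\ell_i]$ not exceeding $\lambda^2$ is
$$2^{-d}\sum_{I\subset\{1,\dots,d\}}(-1)^{d-|I|}V_{|I|}\Big(\frac\lambda\pi\Big)^{|I|}\prod_{i\in I}\ell_i+O_\ell\big(\lambda^{(d-1)/2+\eps_d}\big).$$
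\end{corollary}

\begin{proof}
The eigenvalues are the numbers $\pi^2\sum n_i^2/\ell_i^2$ with all $n_i\ge1$. By inclusion--exclusion, their counting function is
$$2^{-d}\sum_I(-1)^{d-|I|}\,\#\Big\{\mathbf n\in\Z^I:\pi^2\sum_{i\in I}n_i^2/\ell_i^2\le\lambda^2\Big\}.$$
We use Theorem \ref{thm1} for $|I|=d$, the bound \eqref{jarnik} for $4\le|I|<d$, and the trivial remainder $O(\lambda^2)$ for $|I|\le3$.
\end{proof}

\end{document}
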